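# Four more fake projective planes, and the Galois action on all of them

Claude

*Autonomous unpublished manuscript*

**Abstract.** The standard classification lists 100 fake projective planes with 50 fundamental groups. Stover proved that exactly four pairs of these groups have isomorphic profinite completions. We show that the list omits four surfaces. There are 104 fake projective planes, 52 fundamental groups, and exactly six such pairs. The two new pairs consist of incommensurable groups. We also compute the field of moduli of every fake projective plane and prove that it is a field of definition.

## 1. Introduction

A *fake projective plane* is a smooth complex projective surface, other than $\mathbb P^2$, with the Betti numbers of $\mathbb P^2$. The group $\operatorname{Aut}(\mathbb C)$ acts on these surfaces by $X\mapsto X^\tau$. This action preserves the algebraic fundamental group $\pi_1^{\rm alg}(X)=\widehat{\pi_1(X)}$, and hence the finite group $H_1(X,\mathbb Z)$.

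### Previous results

Building on Prasad–Yeung [PY, PY2], Cartwright and Steger [CS] listed fifty fundamental groups $\Gamma_1,\dots,\Gamma_{50}$. We number them as in the appendix of [St]. Each gives two non-isomorphic complex conjugate surfaces $X_j,\overline X_j$ [KK]. The stated conclusion, which is the one used in the current literature, is that there are exactly 100 fake projective planes.

Stover [St, Theorem 1.1] proved that, for $j<j'\le 50$, one has $\widehat\Gamma_j\cong\widehat\Gamma_{j'}$ exactly for the pairs
$$\{34,35\},\quad\{43,44\},\quad\{47,49\},\quad\{48,50\}.\tag{1}$$
In each pair the groups are commensurable and the surfaces are $\operatorname{Aut}(\mathbb C)$-conjugate.

Fields of definition have been found for individual planes. Kato [Kat] obtained $\mathbb Q(\zeta_7)$ for Mumford's plane, and other cases follow from explicit equations, for example [BK, BF, BM].

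### New results

The surfaces $X_{39}$ and $X_{40}$ have Cartwright–Steger names $(\mathcal C_{10},p=2,\emptyset,D_3)$ and $(\mathcal C_{10},p=2,\{17-\},D_3)$. Fix $\tau_0\in\operatorname{Aut}(\mathbb C)$ with $\tau_0(\sqrt2)=-\sqrt2$, and put
$$X_{51}=X_{39}^{\tau_0},\qquad X_{52}=X_{40}^{\tau_0}.$$
Let $\Gamma_{51},\Gamma_{52}$ be their fundamental groups.

**Theorem A.**

1. The surfaces $X_{51},\overline X_{51},X_{52},\overline X_{52}$ are pairwise non-isomorphic fake projective planes. None is homotopy equivalent to a surface in the Cartwright–Steger list.
2. There are exactly 104 fake projective planes, with exactly 52 fundamental groups.
3. For $j<j'\le52$, one has $\widehat\Gamma_j\cong\widehat\Gamma_{j'}$ if and only if $\{j,j'\}$ is one of
$$\{34,35\},\ \{43,44\},\ \{47,49\},\ \{48,50\},\ \{39,51\},\ \{40,52\}.$$
In the last two pairs the groups are not abstractly commensurable.
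4. Two fake projective planes have isomorphic algebraic fundamental groups if and only if they are $\operatorname{Aut}(\mathbb C)$-conjugate. There are forty orbits of size two and six of size four.

Thus Stover's count of 46 algebraic fundamental groups remains correct, but the counts 50 and 100 do not.

The next theorem identifies each of the 46 classes as a Galois set. The *field of moduli* $M(X)$ is the fixed field of $\{\tau:X^\tau\cong X\}$. It lies in every field of definition of $X$. Put
$$E_\pm=\mathbb Q\Big(\sqrt{-7\pm4\sqrt2}\Big)\subset\mathbb C .$$

**Theorem B.** Every fake projective plane $X$ has a model over $M(X)$, which is therefore its smallest field of definition. These fields are as follows.

| $M(X_j)=M(\overline X_j)$ | $j$ | number of surfaces |
|---|---|---|
| $\mathbb Q(\sqrt{-1})$ | 1–3 | 6 |
| $\mathbb Q(\sqrt{-2})$ | 4–6, 41, 42, 45 | 12 |
| $\mathbb Q(\sqrt{-7})$ | 7–19, 46 | 28 |
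| $\mathbb Q(\sqrt{-15})$ | 20–29, 32, 33, 36–38 | 30 |
| $\mathbb Q(\sqrt{-23})$ | 30, 31 | 4 |
| $\mathbb Q(\sqrt5,\sqrt{-3})$ | 34, 35 | 4 |
| $\mathbb Q(\sqrt6,\sqrt{-3})$ | 43, 44 | 4 |
| $\mathbb Q(\sqrt7,\sqrt{-1})$ | 47–50 | 8 |
| one of $E_\pm$ | 39, 40 | 4 |
| the other of $E_\pm$ | 51, 52 | 4 |

**Why four surfaces are missing.** An arithmetic lattice in $\mathrm{PU}(2,1)$ depends on a CM extension $\ell/k$ and on the real place of $k$ at which the group is noncompact. The enumeration fixes that place. This loses nothing when $\ell$ is Galois over $\mathbb Q$. Exactly one of the nine fields $\ell$ that occur is not Galois, and for it the two real places give different surfaces.

**Dependence on earlier work.** Theorem A(1) does not use the completeness of any enumeration. The upper bound 104 uses the enumeration of [PY, CS] at its fixed real place, which we do not recompute. The remaining statements also use Stover's results on the fifty listed groups. These inputs are stated in §2.

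Changing the real place to obtain non-homeomorphic conjugates is an idea of Milne–Suh [MS] and Stover [St2]. Proposition 5 below is a form of the conjugation theorem for Shimura varieties [Mi] and is not claimed as new. Because Theorem A corrects an accepted result, we give a direct proof of that proposition. Its use of commensurators and their fixed points follows [Kaz, Mi].

## 2. Notation and quoted results

Let $B\subset\mathbb P^2$ be the ball of negative lines for a hermitian form of signature $(2,1)$. Then $\operatorname{Aut}(B)=\mathrm{PU}(2,1)\subset\mathrm{PGL}_3(\mathbb C)$. An *arithmetic ball quotient* will mean $X=\Gamma\backslash B$ with $\Gamma$ a torsion-free cocompact arithmetic lattice.

Such a lattice comes with the following data [PY, §1.2]:

- a CM field $E\subset\mathbb C$, with maximal real subfield $k$;
- a central simple $E$-algebra $D\subset M_3(\mathbb C)$ of degree 3, stable under the adjoint involution $*$.

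The adjoint unitary group $\overline G$ of $(D,*)$ is $\mathrm{PU}(2,1)$ at the given embedding of $k$, and $\mathrm{PU}(3)$ at the others. By [Bo], the commensurator of $\Gamma$ in $\mathrm{PU}(2,1)$ is
$$\Lambda=\overline G(k)=\{z\in D^\times:zz^*\in k\}/E^\times .$$
By real approximation, $\Lambda$ is dense in $\mathrm{PU}(2,1)\times \mathrm{PU}(3)^{[k:\mathbb Q]-1}$. By Borel density, $\Gamma$ is Zariski dense in the $E$-group $\mathrm{PGL}_1(D)$.

We always regard $E$ as a **subfield of $\mathbb C$**.

**(Q1)** [Kl, Y, PY, PY2, CS] Every fake projective plane is an arithmetic ball quotient. Its field $E$ is abstractly isomorphic to one of the fields $\ell$ below. There are exactly two places of $E$ above the indicated prime $p$, and complex conjugation exchanges them. The algebra $D$ has invariants $1/3$ and $-1/3$ at these two places and is split elsewhere.

| $\ell$ | $p$ | listed groups $\Gamma_j$ |
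|---|---|---|
| $\mathbb Q(\sqrt{-1})$ | 5 | 1–3 |
| $\mathbb Q(\sqrt{-2})$ | 3 | 4–6 |
| $\mathbb Q(\sqrt{-7})$ | 2 | 7–19 |
| $\mathbb Q(\sqrt{-15})$ | 2 | 20–29 |
| $\mathbb Q(\sqrt{-23})$ | 2 | 30, 31 |
| $\mathbb Q(\sqrt5,\sqrt{-3})$ | 2 | 32–38 |
| $\mathbb Q(\sqrt{-7+4\sqrt2})$ | 2 | 39, 40 |
| $\mathbb Q(\sqrt6,\sqrt{-3})$ | 3 | 41–45 |
| $\mathbb Q(\sqrt7,\sqrt{-1})$ | 2 | 46–50 |

**(Q2)** [PY, §§5, 9; PY2; CS] For each row, one real place $v_o$ of the real subfield of $\ell$ is fixed. The listed groups are all the fake projective plane groups arising from $(\ell,v_o)$.

The two embeddings $\ell\to\mathbb C$ above $v_o$ have the same image. So (Q2) says that the listed surfaces in a row share one subfield $E\subset\mathbb C$, and that every fake projective plane with this subfield is listed.

**(Q3)** [St, Theorem 1.1, Proposition 4.1, §7]

- Among $\Gamma_1,\dots,\Gamma_{50}$, only the pairs (1) have isomorphic profinite completions.
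- For each such pair $j<j'$ and each $\tau$ nontrivial on $k$, the surface $X_j^\tau$ is isomorphic to $X_{j'}$ or $\overline X_{j'}$.
- $H_1(X_{39},\mathbb Z)=\mathbb Z/14$ and $H_1(X_{40},\mathbb Z)=\mathbb Z/7$.

**(Q4)** [CS; Ke, Theorem 1.1, Corollary 1.2] The automorphism group of a listed surface is trivial, $C_3$, $C_3^2$ or $C_7\rtimes C_3$. An automorphism of order 3 of a fake projective plane has exactly three fixed points. At each, its tangent eigenvalues are $\omega,\omega^2$, where $\omega=e^{2\pi i/3}$. If the group is $C_3^2$, it has exactly four non-free orbits, each with stabilizers of order 3.

We also use Mostow rigidity: compact ball quotient surfaces with isomorphic fundamental groups are isomorphic or complex conjugate.

## 3. Conjugating an arithmetic ball quotient

### 3.1. Elliptic elements

Consider the regular class function
$$t(g)=\frac{(\operatorname{tr}g)^3}{\det g}$$
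on $\mathrm{PGL}_3$. It is also used in [Ke, §4], where the argument is credited to Steger. Using reduced trace and norm, $t$ is defined on $\mathrm{PGL}_1(A)$ for any central simple algebra $A$ of degree 3.

Call $g\in\mathrm{PU}(2,1)$ *elliptic* if it fixes a point of $B$. The elliptic elements with three distinct eigenvalues form a nonempty open set $\Omega$.

**Lemma 1.** The field $E$ is generated over $\mathbb Q$ by the numbers $t(g)$ with $g\in\Lambda$ elliptic.

*Proof.* These numbers lie in $E$. It suffices to show that every embedding $\iota:E\to\mathbb C$ other than the inclusion moves one of them.

If $\iota$ is the identity on $k$, it is complex conjugation. The function $t$ is not real on $\Omega$, since $\operatorname{diag}(1,1,i)$ lies in the closure of $\Omega$ and has $t=11-2i$. By density, $t(g)\notin\mathbb R$ for some $g\in\Lambda\cap\Omega$.

Otherwise, $g\mapsto\iota(t(g))$ is a nonconstant continuous function of the image of $g$ in one of the factors $\mathrm{PU}(3)$. Density in $\mathrm{PU}(2,1)\times\mathrm{PU}(3)$ gives $g\in\Lambda\cap\Omega$ with $\iota(t(g))\ne t(g)$. ∎

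In particular, $E$ depends only on the complex surface $X$ and is unchanged in finite étale covers. We write $E=E_X$.

**Lemma 2.** Let $r$ be any abstract homomorphism from $\Lambda$ to a linear algebraic group. Then $r(\Lambda\cap\Omega)$ and $r(\Lambda)$ have the same Zariski closure.

*Proof.* For an open neighbourhood $U$ of $1$ in $\mathrm{PU}(2,1)$, let $Z_U$ be the Zariski closure of $r(\Lambda\cap U)$. By noetherianity there is $U_0$ such that $Z_U=Z_{U_0}=:Z$ for all $U\subset U_0$. Taking $U=U^{-1}$ with $UU\subset U_0$ shows that $Z$ is a group.

Let $\Lambda_0$ be generated by $\Lambda\cap U$. Its closure contains $U$, so $\Lambda_0$ is dense in the connected group $\mathrm{PU}(2,1)$. For $\lambda\in\Lambda$, the set $\lambda U$ therefore meets $\Lambda_0$, which forces $\lambda\in\Lambda_0$. Hence $Z$ is the Zariski closure of $r(\Lambda)$.

Finally, $\Omega$ contains $\lambda U$ for some $\lambda\in\Lambda$ and some small $U$, and $r(\lambda)Z_U=Z$. ∎

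**Lemma 3.** Let $A_1,A_2$ be central simple algebras of degree 3 over a field $K$ of characteristic zero. Let $r_i:\Lambda\to A_i^\times/K^\times$ be homomorphisms with Zariski dense images. Suppose $t(r_1(g))=t(r_2(g))$ for all elliptic $g\in\Lambda$. Then $r_2=\phi\circ r_1$ for a $K$-algebra isomorphism $\phi:A_1\to A_2$.

*Proof.* Let $H\subset\mathrm{PGL}_1(A_1)\times\mathrm{PGL}_1(A_2)$ be the Zariski closure of $(r_1,r_2)(\Lambda)$. It is defined over $K$ and surjects onto both factors.

By Lemma 2, $t(h_1)=t(h_2)$ on $H$, so $H$ is a proper subgroup. The factors are simple and adjoint. By Goursat's lemma, $H$ is the graph of a $K$-isomorphism that preserves $t$.

Over $\overline K$, an automorphism of $\mathrm{PGL}_3$ is either inner, or inner composed with inverse transpose. The second kind does not preserve $t$, as $\operatorname{diag}(1,1,2)$ shows. So our isomorphism is induced by a unique algebra isomorphism over $\overline K$. By uniqueness, this algebra isomorphism is defined over $K$. ∎

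### 3.2. The algebraic universal cover

Let $\widetilde X$ be the $\mathbb C$-scheme $\varprojlim_\Delta \Delta\backslash B$, where $\Delta$ runs over the finite index subgroups of $\Gamma$. Denote its projections by $q_\Delta$. It is the universal pro-finite-étale cover of $X$, with deck group $\widehat\Gamma$.

Since $\Gamma$ is residually finite, the natural map $B\to\widetilde X(\mathbb C)$, $b\mapsto[b]$, is injective. Every $\mathbb C$-point has the form $u[b]$ with $u\in\widehat\Gamma$. The projections $q_\Delta$ induce isomorphisms on tangent spaces.

An element $g\in\Lambda$ gives isomorphisms $\Delta\backslash B\to g\Delta g^{-1}\backslash B$, which are algebraic by GAGA. Thus $\Lambda$ embeds in $\mathcal A=\operatorname{Aut}_{\mathbb C}(\widetilde X)$, and $\Lambda\cap\widehat\Gamma=\Gamma$.

For a finite place $w$ of $E$, put $P_w=D_w^\times/E_w^\times$.

**Lemma 4.**

(a) If $a\in\mathcal A$ and $a[b]=[b']$, then $a\in\Lambda$ and $ab=b'$. Consequently $\mathcal A=\widehat\Gamma\Lambda$.

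(b) The inclusion $\Lambda\to P_w$ extends to a homomorphism $\rho_w:\mathcal A\to P_w$ that is continuous on $\widehat\Gamma$.

*Proof.* (a) Since $\Delta\backslash B$ is of finite presentation over $\mathbb C$, the map $q_\Delta\circ a$ factors through a morphism $f:\Delta_1\backslash B\to\Delta\backslash B$ for some $\Delta_1$. The differential of $f$ is everywhere bijective, so $f$ is a finite covering. It lifts to an automorphism $g_\Delta$ of $B$ with $g_\Delta b=b'$, and $g_\Delta$ commensurates $\Gamma$.

Every $g_\Delta$ lifts the same map $B\to X$, namely $y\mapsto q_\Gamma(a[y])$. By uniqueness of lifts, they all equal a single $g\in\Lambda$. Then $q_\Delta a=q_\Delta g$ for all $\Delta$, so $a=g$.

For arbitrary $a\in\mathcal A$, write $a[b]=u[b']$ and apply this to $u^{-1}a$.

(b) Conjugation by $g\in\Lambda$ carries $\widehat\Delta$ onto $\widehat{g\Delta g^{-1}}$ for all sufficiently small $\Delta$. Hence $\mathcal A$ is a topological group with $\widehat\Gamma$ as an open subgroup. By (a), $\Lambda$ is dense in it.

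The arithmetic group $\Gamma$ has compact, hence profinite, closure in $P_w$. So its inclusion extends continuously to $\hat\rho:\widehat\Gamma\to P_w$. Put $\rho_w(ug)=\hat\rho(u)g$ for $u\in\widehat\Gamma$ and $g\in\Lambda$. This is well defined because $\Lambda\cap\widehat\Gamma=\Gamma$. It is continuous, and multiplicative on the dense subgroup $\Lambda$, so it is a homomorphism. ∎

### 3.3. Equivariance

Call an isomorphism of schemes $X\to X'$ *$\tau$-linear* if it is the canonical map $X\to X^\tau$, which applies $\tau$ to coordinates, followed by a $\mathbb C$-isomorphism. It induces $\tau$-linear maps on tangent spaces. It also lifts to a $\tau$-linear isomorphism $\widetilde X\to\widetilde X'$.

**Proposition 5.** Let $X,X'$ be arithmetic ball quotients with data $(E,D)$ and $(E',D')$. Let $s:\widetilde X\to\widetilde X'$ lift a $\tau$-linear isomorphism $X\to X'$.

(a) $E'=\tau(E)$.

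(b) Let $w$ be a finite place of $E$ and put $w'=\tau w$. There is a ring isomorphism $\phi:D_w\to D'_{w'}$, extending the isomorphism $E_w\to E'_{w'}$ induced by $\tau$, such that
$$\rho'_{w'}(sgs^{-1})=\phi(\rho_w(g))\qquad(g\in\Lambda).$$

*Proof.* (a) Let $g\in\Lambda$ fix $b\in B$. Suppose a matrix representing $g$ has eigenvalue $\lambda_0$ on the line $b$, and eigenvalues $\lambda_1,\lambda_2$ on $b^\perp$. The derivative $J$ of $g$ on $T_bB=\operatorname{Hom}(b,\mathbb C^3/b)$ has eigenvalues $\lambda_1/\lambda_0$ and $\lambda_2/\lambda_0$. Therefore
$$t(g)=\frac{(1+\operatorname{tr}J)^3}{\det J}.$$

Write $s[b]=u[b']$ with $u\in\widehat{\Gamma'}$. The $\mathbb C$-automorphism $g'=u^{-1}sgs^{-1}u$ of $\widetilde X'$ fixes $[b']$. By Lemma 4(a), it is an elliptic element of $\Lambda'$. Its derivative at $b'$ is obtained from $J$ by conjugating with a $\tau$-linear bijection. Hence
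$$t(g')=\tau(t(g)).\tag{2}$$
Lemma 1 gives $\tau(E)\subset E'$. The same argument for $s^{-1}$ gives equality.

(b) Put $K=E'_{w'}$, $A_1=D\otimes_{E,\tau}K$ and $A_2=D'_{w'}$. Let $r_1:\Lambda\to A_1^\times/K^\times$ be the natural map, and let $r_2(g)=\rho'_{w'}(sgs^{-1})$.

The image of $r_1$ is Zariski dense. Since $s\Gamma s^{-1}$ is dense in $\widehat{\Gamma'}$, the $w'$-adic closure of $r_2(\Gamma)$ contains $\Gamma'$. So the image of $r_2$ is Zariski dense too.

For elliptic $g$, the element $r_2(g)$ is conjugate to $\rho'_{w'}(g')$. By (2),
$$t(r_2(g))=\tau(t(g))=t(r_1(g)).$$
Now apply Lemma 3. ∎

For a fake projective plane $X$, let $w_X$ be the unique place of $E_X$ at which $D$ has invariant $1/3$. By Proposition 5 with $\tau=1$, it depends only on $X$. For general $\tau$ we obtain
$$E_{X^\tau}=\tau(E_X),\qquad w_{X^\tau}=\tau(w_X).\tag{3}$$
Complex conjugation preserves the CM field $E_X$ and moves $w_X$. Thus
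$$E_{\overline X}=E_X,\qquad \overline X\not\cong X.\tag{4}$$

## 4. Proof of Theorem A

Put $\theta_\pm=i\sqrt{7\mp4\sqrt2}$, so that $E_\pm=\mathbb Q(\theta_\pm)$. Each $E_\pm$ is a quartic CM field with maximal real subfield $\mathbb Q(\sqrt2)$.

The minimal polynomial of $\theta_+$ is $x^4+14x^2+17$, with roots $\pm\theta_+,\pm\theta_-$. So the only subfields of $\mathbb C$ isomorphic to $E_+$ are $E_+$ and $E_-$, and $\tau_0$ exchanges them. Moreover
$$\theta_+\theta_-=-\sqrt{17}$$
is real and does not lie in $\mathbb Q(\sqrt2)$. Hence $E_+\neq E_-$. By (3),
$$E_{X_{51}}\ne E_{X_{39}},\qquad E_{X_{52}}\ne E_{X_{40}}.\tag{5}$$

**Part 1.** Conjugation preserves Betti numbers and fixes $\mathbb P^2$, so $X_{51}$ and $X_{52}$ are fake projective planes. By (Q3), their first homology groups are $\mathbb Z/14$ and $\mathbb Z/7$. Together with (4), this shows that the four surfaces are pairwise non-isomorphic.

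Suppose $\Gamma_{51}\cong\Gamma_j$ with $j\le50$. Mostow rigidity and (4) give $E_{X_j}=E_{X_{51}}$. The table in (Q1) forces $j\in\{39,40\}$. First homology excludes $j=40$, and (5) excludes $j=39$. The same argument, with 39 and 40 exchanged, applies to $\Gamma_{52}$.

**Part 2.** Let $X$ be a fake projective plane that is not listed. Eight of the fields in (Q1) are Galois over $\mathbb Q$, so each has only one image in $\mathbb C$. By (Q1) and (Q2), $E_X$ must be the member of $\{E_+,E_-\}$ different from $E_{X_{39}}$.

By (3) and (Q2), $X^{\tau_0^{-1}}$ is then one of $X_{39},\overline X_{39},X_{40},\overline X_{40}$. So there are at most four unlisted surfaces. Part 1 supplies four, with two new fundamental groups.

**Part 3.** By construction, $\widehat\Gamma_{51}\cong\widehat\Gamma_{39}$ and $\widehat\Gamma_{52}\cong\widehat\Gamma_{40}$. Since 39 and 40 do not occur in (1), the list of pairs follows from (Q3).

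Suppose $\Gamma_{39}$ and $\Gamma_{51}$ had isomorphic finite index subgroups. The corresponding covers would be isomorphic or complex conjugate, so they would have the same field $E$. This contradicts (5). The pair $\{40,52\}$ is treated in the same way.

**Part 4.** By (Q3) and the construction of $X_{51},X_{52}$, the four surfaces belonging to each of the six pairs are conjugate. Each of the other forty groups gives two complex conjugate surfaces. Part 3 shows that these 46 sets have distinct algebraic fundamental groups, so they are exactly the orbits. ∎

**Remark (an independent check).** The incommensurability also follows from [MS, Theorem 1.3]. Conjugation by $\tau_0$ keeps the group at every finite place of $k=\mathbb Q(\sqrt2)$ and exchanges the two real places. Commensurability would therefore require the nontrivial automorphism of $k$ to preserve the extension $\ell/k$. But $-7+4\sqrt2$ has norm 17, so $\ell/k$ ramifies at exactly one of the two primes above 17.

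## 5. The fields of moduli

Compact ball quotient surfaces are rigid, and hence are defined over number fields. So $\operatorname{Aut}(\mathbb C)$ acts on the 104 surfaces through a finite Galois group, and $[M(X):\mathbb Q]$ is the size of the orbit of $X$. By Theorem A, this degree is 4 for the six pairs and 2 otherwise.

Let $R\subset E_X$ be the fixed field of
$$\{\alpha\in\operatorname{Aut}(E_X):\alpha w_X=w_X\}.$$
If $X^\tau\cong X$, then (3) shows that $\tau$ preserves both $E_X$ and $w_X$. So $\tau$ fixes $R$ pointwise, and
$$R\subset M(X).$$

**The non-Galois field.** If $E_X=E_\pm$, its only nontrivial automorphism is complex conjugation, which moves $w_X$. Thus $R=E_X$. Comparing degrees gives $M(X)=E_X$.

**The Galois fields.** Here $R$ is the decomposition field of $w_X$. There are exactly two places above $p$, so $R$ is the quadratic subfield in which $p$ splits. If $E_X$ is quadratic, then $R=E_X$. The other cases are:

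| $E_X$ | $p$ | $R$ |
|---|---|---|
| $\mathbb Q(\sqrt5,\sqrt{-3})$ | 2 | $\mathbb Q(\sqrt{-15})$ |
| $\mathbb Q(\sqrt6,\sqrt{-3})$ | 3 | $\mathbb Q(\sqrt{-2})$ |
| $\mathbb Q(\sqrt7,\sqrt{-1})$ | 2 | $\mathbb Q(\sqrt{-7})$ |

If the orbit has size two, then $M(X)=R$.

Otherwise $X$ is conjugate to $X_j$, where $j<j'$ is one of the pairs (1). By (Q3), no $\tau$ that is nontrivial on $k$ stabilizes $X_j$. Hence $M(X_j)\supset kR=E_{X_j}$, and comparing degrees gives equality. This field is Galois, so it is the field of moduli of every surface in the orbit.

This proves the table in Theorem B. In every case,
$$M(X)\subset E_X,\qquad [E_X:M(X)]\le2.\tag{6}$$

## 6. Descent to the field of moduli

Fix a fake projective plane $X$ and a model $X_0$ over $\overline{\mathbb Q}$. Put $M=M(X)$, $G_M=\operatorname{Gal}(\overline{\mathbb Q}/M)$ and $A=\operatorname{Aut}(X)$. Since $X$ is conjugate to a listed surface, (Q4) applies to it.

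Isomorphism schemes between canonically polarized surfaces are finite. So all isomorphisms between conjugates of $X_0$ are defined over $\overline{\mathbb Q}$. The automorphisms of $X_0$ that are semilinear over elements of $G_M$ therefore form an extension
$$1\to A\to\mathcal E\to G_M\to1.\tag{7}$$
It is profinite, with open subgroups supplied by models over number fields. By Weil descent [W], it suffices to split (7) continuously.

If $A=1$, there is nothing to prove.

If $A=C_7\rtimes C_3$, then $A$ has trivial centre, so
$$\mathcal E\cong\operatorname{Aut}(A)\times_{\operatorname{Out}(A)}G_M.$$
The map $\operatorname{Aut}(A)=C_7\rtimes C_6\to\operatorname{Out}(A)=C_2$ splits. Hence (7) splits.

Now suppose $A$ is $C_3$ or $C_3^2$. The obstruction lies in $H^2(G_M,A)$, and restriction to a Sylow pro-3 subgroup $S\subset G_M$ is injective on this group. It therefore suffices to split $\mathcal E_S\to S$, where $\mathcal E_S$ is the preimage of $S$.

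The group $\mathcal E_S$ is pro-3. Since $S$ has no quotient of order two, it fixes $\omega$. By (6), it also fixes $E=E_X$ pointwise.

**Lemma 6.** Let $1\to C\to\mathcal H\to S\to1$ be a profinite extension with $|C|=3$. Suppose $\mathcal H$ acts continuously and semilinearly on a discrete $\overline{\mathbb Q}$-vector space $V$ of finite dimension prime to 3. If $C$ acts by a nontrivial scalar character, then the extension splits continuously.

*Proof.* Replacing $V$ by $\det V$, we may assume $\dim V=1$. The action on $V^{\otimes3}$ factors through $S$. By Hilbert's Theorem 90, it has a nonzero invariant vector $e$.

The group $\mathcal H$ permutes the three vectors $v$ with $v^{\otimes3}=e$, and $C$ permutes them simply transitively. The stabilizer of one of them is an open subgroup that maps isomorphically onto $S$. ∎

### 6.1. The case $A=C_3^2$

We use a tangent line at a marked point, in the spirit of [DE].

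The pro-3 group $S$ permutes the four non-free $A$-orbits, so it preserves one. Choose $x$ in that orbit. Its stabilizer $\mathcal H\subset\mathcal E_S$ is an extension of $S$ by $C=A_x\cong C_3$.

The subgroup $C$ is central because $\mathcal H$ is pro-3. Since $S$ fixes $\omega$, the group $\mathcal H$ preserves each of the two eigenlines of $C$ in $T_xX_0$. By (Q4), $C$ acts nontrivially on each. Lemma 6 splits $\mathcal H\to S$, and hence $\mathcal E_S\to S$.

### 6.2. The case $A=\langle g\rangle\cong C_3$

Here $S$ may permute the three fixed points $x_1,x_2,x_3$ transitively. We will instead find $V$ in the cohomology of a torsion line bundle.

Let $N\subset\Lambda$ be the normalizer of $\Gamma$, so that $N/\Gamma=A$. For each $i$, choose a lift $z_i\in N$ of $g$ that fixes a point of $B$ above $x_i$. Since $\Gamma$ acts freely, $z_i$ has order 3.

Let $\widetilde X_0$ be the universal pro-finite-étale cover of $X_0$. Its base change to $\mathbb C$ is $\widetilde X$. Let $\Pi$ be the profinite group of all lifts of elements of $\mathcal E_S$ to $\widetilde X_0$. There are exact sequences
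$$1\to\widehat\Gamma\to\Pi\to\mathcal E_S\to1,\qquad 1\to\widehat N\to\Pi\to S\to1.$$
Put $w=w_X$. Since $D_w$ is a division algebra, $P_w$ is compact.

**Step 1: $\rho_w|_{\widehat N}$ extends to a continuous homomorphism $\rho:\Pi\to P_w$.**

Let $s\in\Pi$, and extend its image in $S$ to $\tau\in\operatorname{Aut}(\mathbb C)$. Then $s$ gives a $\tau$-linear automorphism of $\widetilde X$, and $\tau$ is the identity on $E$. By Proposition 5(b) and Skolem–Noether, there is $\rho(s)\in P_w$ with
$$\rho_w(sns^{-1})=\rho(s)\rho_w(n)\rho(s)^{-1}\tag{8}$$
for all $n\in N$. By continuity, (8) holds for all $n\in\widehat N$.

Zariski density of $\Gamma$ makes $\rho(s)$ unique. So $\rho$ is a homomorphism extending $\rho_w|_{\widehat N}$. Equations (8) show that its graph is closed in the compact group $\Pi\times P_w$. Hence $\rho$ is continuous.

**Step 2: there is a continuous character $\psi:\Pi\to\mu_3$ with $\psi(z_1)=\omega$.**

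Represent $z_1$ by $z\in D^\times$. Then $z$ is not central, and $z^3=c\in E^\times$. Since $D_w$ is a division algebra of degree 3, $E_w[z]$ is a cubic field extension of $E_w$. So $T^3-c$ is irreducible over $E_w$, and $\operatorname{Nrd}(z)=c$ is not a cube in $E_w$.

Thus
$$\operatorname{Nrd}\circ\rho:\Pi\to E_w^\times/(E_w^\times)^3$$
is nontrivial on $z_1$. The target is a finite elementary abelian 3-group. Compose with a suitable character of it.

**Step 3: a line bundle.**

Let $Y=\widetilde X_0/(\widehat\Gamma\cap\ker\psi)$, a finite étale cover of $X_0$. For $s\in\Pi$ with image $\sigma_s\in S$, define
$$s(y,a)=(sy,\ \psi(s)\,\sigma_s(a))\qquad\text{on }Y\times\mathbb A^1.$$
This is an action because $S$ fixes $\mu_3$.

The quotient $L=(Y\times\mathbb A^1)/\widehat\Gamma$ is a line bundle on $X_0$ with $L^{\otimes3}$ trivial. It carries a semilinear action of $\mathcal E_S$. Since $\psi$ is continuous, an open subgroup acts through a model of $(X_0,L)$ over a finite extension of $\overline{\mathbb Q}^{S}$. So the action on each $H^q(X_0,L)$ is continuous.

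The automorphism $g$ acts on the fibre $L_{x_i}$ by $\varepsilon_i=\psi(z_i)\in\mu_3$, and $\varepsilon_1=\omega$.

**Step 4: an eigenspace of dimension prime to 3.**

Let $V^q_a$ be the $\omega^a$-eigenspace of $g$ on $H^q(X_0,L)$, and put $m_a=\sum_q(-1)^q\dim V_a^q$. Since $L$ is torsion, Riemann–Roch gives
$$m_0+m_1+m_2=\chi(\mathcal O_X)=1.\tag{9}$$
The holomorphic Lefschetz formula and (Q4) give
$$m_0+m_1\omega+m_2\omega^2=\sum_{i=1}^3\frac{\varepsilon_i}{(1-\omega)(1-\omega^2)}=\frac{\varepsilon_1+\varepsilon_2+\varepsilon_3}{3}.\tag{10}$$

By (9), the left side of (10) is congruent to 1 modulo $1-\omega$. It is therefore a nonzero element of $\mathbb Z[\omega]$, and has absolute value at least 1. The triangle inequality forces $\varepsilon_1=\varepsilon_2=\varepsilon_3=\omega$. Equations (9) and (10) now give
$$(m_0,m_1,m_2)=(0,1,0).$$

So some $V_1^q$ has dimension prime to 3. The element $g$ is central in the pro-3 group $\mathcal E_S$, and $S$ fixes $\omega$. Hence $\mathcal E_S$ preserves $V_1^q$. Lemma 6 splits $\mathcal E_S\to S$.

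This completes the proof of Theorem B. ∎
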